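\documentclass[11pt]{article}
\usepackage[hmargin=2.5cm,vmargin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\Re{\mathrm{Re}\,}
\def\A{\mathscr{A}}
\def\P{\mathscr{P}}
\def\Q{\mathscr{Q}}
\def\H{\mathscr{H}}
\def\L{\mathfrak{L}}

\title{On superposition and uniqueness for free Fokker--Planck equations and trace-preserving derivations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The free Fokker--Planck equation is the infinite system of moment equations that describes several large Hermitian matrices moving by Brownian motion with a drift. The marginal laws of a free stochastic differential equation always solve it. We prove the converse, in any number of non-commuting variables and with no regularity of the drift. The results can be stated informally as follows:
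\begin{itemize}
\item[(i)] \emph{Every bounded solution of the free Fokker--Planck equation with square-integrable drift is the curve of marginals of a weak solution of the free stochastic equation.}
\item[(ii)] \emph{Pathwise uniqueness for the stochastic equation implies uniqueness for the moment equations.}
\end{itemize}
Both rest on a dilation theorem: every trace-preserving derivation of a tracial von Neumann algebra with values in $L^2$ integrates to a flow on a larger tracial algebra. In particular, Voiculescu's exponentiation problem for trace-preserving vector fields always has a solution once the algebra may be enlarged. Mollification, which is the basis of the classical superposition principle, is replaced by a construction of unitaries from completely positive maps.
\end{abstract}

\tableofcontents

\section{Introduction}

The free Fokker--Planck equation, also known as the system of time-dependent loop equations, reads
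\begin{equation}\label{int-fp}
\frac{d}{dt}\mu_t(P)=\sum_{j=1}^d\mu_t\big(b_{t,j}\,D_jP\big)+\frac{\kappa}{2}\sum_{j=1}^d(\mu_t\otimes\mu_t)(\partial_jD_jP),\qquad \forall P\in\C\langle x_1,\dots,x_d\rangle .
\end{equation}
The unknown $\mu_t$ is a linear functional on the polynomials in $d$ non-commuting self-adjoint variables, $b$ is the drift, and $\kappa\geq0$ is the strength of the noise. The difference quotients and cyclic derivatives are defined on monomials by
$$
\partial_jP=\sum_{P=Ax_jB}A\otimes B,\qquad D_jP=\sum_{P=Ax_jB}BA .
$$
We require of the solutions that they be laws of bounded operators, which amounts to two constraints:
\begin{itemize}
\item \underline{Tracial state}: $\mu_t(1)=1$, $\mu_t(P^*P)\geq0$ and $\mu_t(PQ)=\mu_t(QP)$.
\item \underline{Boundedness}: for some $R>0$, one has $|\mu_t(x_{j_1}\cdots x_{j_k})|\leq R^k$ for all monomials and all $t$.
\end{itemize}
By the free It\^o formula of Biane and Speicher \cite{BS1,BS2}, equation \eqref{int-fp} is satisfied by the laws of any bounded solution of
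\begin{equation}\label{int-sde}
dX_t=b_t(X_t)\,dt+\sqrt\kappa\,dS_t ,
\end{equation}
where $S$ is a free Brownian motion. This article is about the converse: does every solution of \eqref{int-fp} come from a solution of \eqref{int-sde}?

In classical probability the answer is given by the superposition principle. It is due to Smirnov \cite{Smi} and Ambrosio \cite{Amb} for continuity equations (see \cite[Thm.~8.2.1]{AGS}), and to Figalli \cite{Fig} and Trevisan \cite{Tre} for diffusions. An earlier stationary form is the theorem of Echeverr\'{\i}a \cite{Ech}. The principle transfers uniqueness from trajectories to the partial differential equation, and it identifies the Eulerian and Lagrangian formulations of variational problems.

The same needs arise in free probability. Large deviations of several Hermitian Brownian motions have been studied through the curve of marginals \cite{CDG} and through the law of the whole process \cite{BCG}, and the lack of control on equations with rough drift is a main obstacle in that theory \cite{Gui}. Free stochastic control is formulated in terms of processes in \cite{GJNP}. Well-posedness of \eqref{int-sde} is known for regular coefficients \cite{BS2,GS,WY}. However, as observed for one variable in \cite[Remark 3.4]{MA}, this does not by itself give uniqueness for the equation on laws, since a solution of the latter might not be represented by any process.

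Two earlier results come closest to ours, and both concern constant curves. When $\kappa=0$, a constant solution of \eqref{int-fp} is a vector field orthogonal to the cyclic gradients. Voiculescu \cite{VoiC} asked which of these fields exponentiate to groups of automorphisms. He proved that polynomial fields do, as well as power series of large radius of convergence; see \cite[Prop.~4.1]{LG} for a recent criterion of commutator type. When $\kappa>0$, Dabrowski \cite{Dab1} constructed stationary solutions of \eqref{int-sde} whose drift is a multiple of the conjugate variables. For this he dilated all conservative symmetric Markov semigroups, a result found independently by Junge, Ricard and Shlyakhtenko. He also dilated certain semigroups of sectorial Dirichlet forms whose antisymmetric part is a derivation. A pure derivation has no symmetric part and is not in this class. To our knowledge, no representation of general solutions of \eqref{int-fp} was available for $d\geq2$, with or without noise.

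\bigskip
The classical proofs do not adapt. The usual one convolves the solution with a smooth kernel in order to obtain a Lipschitz drift, and no such regularization of non-commutative laws is known. Nor can one approximate by matrices, since a law need not have matrix models \cite{GJNS}. Finally, a Markov kernel always defines a coupling of its marginals, whereas a trace-preserving completely positive map need not come from any tracial coupling \cite{HM}.

Our starting point is that this last obstruction costs only a constant factor if the error is measured in $L^1$. To a completely positive map we attach an operator-valued circular element, and its polar part turns out to be a unitary that imitates the map. A derivation produces, by vanishing viscosity, completely positive maps whose transport error over a time $h$ is $o(h)$. A constant factor does not affect such an estimate, so the unitaries can be iterated and give a flow in the limit. The contributions of this article are the following:
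\begin{itemize}
\item \emph{Duality}: the bounded solutions of \eqref{int-fp} with square-integrable drift are exactly the marginals of the bounded weak solutions of \eqref{int-sde}.
\item \emph{Uniqueness and existence principles}: pathwise uniqueness for \eqref{int-sde} implies uniqueness for \eqref{int-fp}, and every trace-preserving derivation with values in $L^2$ generates a flow on an extension of the algebra.
\item \emph{Applications}: we obtain stability for loop equations with discontinuous drift, the equality of the Eulerian and Lagrangian actions, and an exponentiation criterion. An example shows that the extension of the algebra is necessary.
\end{itemize}
We treat only additive noise and square-integrable drifts. The classical principle holds for integrable drifts, and we do not know whether the free one does. Dabrowski's stationary theorem allows integrable conjugate variables and is therefore not contained in ours. We also make no claim that the algebras constructed here are Connes-embeddable.

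\subsection{Preliminaries}\label{prelim}

\emph{Notations}: A \emph{tracial algebra} $(M,\tau)$ is a von Neumann algebra with a faithful normal tracial state. Inclusions are unital and preserve the trace. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the norm of $L^p(M)$, and $\langle x,y\rangle=\tau(x^*y)$. Inner products of $d$-tuples are summed over the components. A \emph{Markov map} on $M$ is a unital, completely positive, trace-preserving map $\Phi$. It is normal, it extends to a contraction of $L^2(M)$, and its Hilbert space adjoint $\Phi^\dagger$ is again a Markov map. A \emph{flow} is a one-parameter group of trace-preserving automorphisms that is strongly continuous on $L^2$. We fix a free ultrafilter $\omega$ on $\mathbb N$.

\bigskip\noindent
\emph{Derivations}: We consider a $\sigma$-weakly dense unital $*$-subalgebra $\A\subset M$ and a linear map $\delta:\A\to L^2(M)$ such that
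\begin{equation}\label{A0}\tag{A0}
\delta(aa')=\delta(a)a'+a\,\delta(a'),\qquad \delta(a^*)=\delta(a)^*,\qquad \tau(\delta a)=0,\qquad\forall a,a'\in\A .
\end{equation}

\bigskip\noindent
\emph{Laws and vector fields}: Let $\P=\C\langle x_1,\dots,x_d\rangle$ and $DP=(D_1P,\dots,D_dP)$. The law of a self-adjoint $d$-tuple $X$ is $\lambda_X(P)=\tau(P(X))$. The set of laws of tuples with $\max_j\|X_j\|\leq R$ is denoted by $\Sigma_R$, and carries the topology of convergence of moments. If $\lambda_X=\lambda$, the GNS space $L^2(\lambda)$ is identified with $L^2(W^*(X))$ by a map that we write $f\mapsto f(X)$. The distance of Biane and Voiculescu \cite{BV} is
$$
W_2(\lambda,\lambda')=\inf\{\|X-X'\|_2:\ \lambda_X=\lambda,\ \lambda_{X'}=\lambda'\},
$$
where $X$ and $X'$ lie in a common tracial algebra.

Let $I$ be a compact interval and $\mu:I\to\Sigma_R$ a continuous curve. The space of vector fields along $\mu$ is
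$$
\H(\mu)=\int_I^\oplus L^2(\mu_t)^d\,dt,\qquad \|b\|_\mu^2=\int_I\|b_t\|^2_{L^2(\mu_t)^d}\,dt .
$$
It is the completion of the space $\Q=(C^1(I)\otimes\P)^d$ of polynomial fields. We write $\|b\|_{\mu,J}$ for the norm taken over a subinterval $J$. If $(X_t)$ is an $L^2$-continuous path in a tracial algebra $N$ with $\lambda_{X_t}=\mu_t$, then $b\mapsto(b_t(X_t))_{t\in I}$ is an isometry from $\H(\mu)$ into $L^2(I;L^2(N)^d)$. Our standing assumption is
\begin{equation}\label{A1}\tag{A1}
\mu:I\to\Sigma_R\ \text{ is continuous},\qquad b=b^*\in\H(\mu).
\end{equation}

\bigskip\noindent
\emph{Fokker--Planck equations}: Put $\L(\lambda,P)=\frac12\sum_j(\lambda\otimes\lambda)(\partial_jD_jP)$. A pair $(\mu,b)$ satisfying \eqref{A1} solves \eqref{int-fp} if
\begin{equation}\label{FP}\tag{FP$_\kappa$}
\mu_t(P)-\mu_s(P)=\int_s^t\Big(\langle b_r,DP\rangle_{L^2(\mu_r)^d}+\kappa\,\L(\mu_r,P)\Big)\,dr,\qquad\forall s,t\in I,\ \forall P\in\P .
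\end{equation}
For $\kappa=0$ this is the free continuity equation. Unless stated otherwise, $I=[0,T]$.

\bigskip\noindent
\emph{Stochastic equations}: A filtration of $N$ is an increasing family of von Neumann subalgebras $(N_t)_{t\in[0,T]}$. A free Brownian motion is a family of self-adjoint tuples $S_t\in N_t^d$, with $S_0=0$, such that for $s<t$ the increment $S_t-S_s$ is a free semicircular family of variance $t-s$ which is free from $N_s$.

\begin{defn}
Let $(\mu,b)$ satisfy \eqref{A1}. A weak solution of \eqref{int-sde} with marginals $\mu$ consists of a filtered tracial algebra $N$, a free Brownian motion $S$, and an $L^2$-continuous path of self-adjoint tuples $X_t\in N_t^d$ such that $\lambda_{X_t}=\mu_t$ and
\begin{equation}\label{SDE}
X_t=X_0+\int_0^tb_r(X_r)\,dr+\sqrt\kappa\,S_t,\qquad\forall t\in[0,T].
\end{equation}
\end{defn}

To speak of uniqueness, the drift must be defined at more than one law. A \emph{drift rule} $\mathbf b$ assigns to each $(t,\lambda)\in[0,T]\times\Sigma_R$ a self-adjoint element $\mathbf b(t,\lambda)\in L^2(\lambda)^d$, and we abbreviate $\mathbf b(t,X)=\mathbf b(t,\lambda_X)(X)$. A solution of \eqref{FP} or \eqref{SDE} with rule $\mathbf b$ is a solution with $b_t=\mathbf b(t,\mu_t)$ for which \eqref{A1} holds. \emph{Pathwise uniqueness} means that two solutions of \eqref{SDE} with rule $\mathbf b$ coincide whenever they have the same filtered algebra, the same $S$ and the same $X_0$.

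\subsection{Highlighted results}

\begin{thm}[Duality]\label{thm1}
Let $\kappa\geq0$ and let $(\mu,b)$ satisfy \eqref{A1}. Then $(\mu,b)$ solves \eqref{FP} if and only if \eqref{SDE} has a weak solution with marginals $\mu$.

Moreover, let $(\mu^i,b^i)$, $1\leq i\leq m$, be solutions of \eqref{FP}, and let $X_0^i$ be tuples of laws $\mu_0^i$ in one tracial algebra $B$. Then the $m$ weak solutions can be realized in one filtered algebra with $B\subset N_0$, with the same free Brownian motion and with the initial values $X_0^i$.
\end{thm}

\begin{thm}[Uniqueness principle]\label{thm2}
Let $\mathbf b$ be a drift rule. If pathwise uniqueness holds, then \eqref{FP} has at most one solution with rule $\mathbf b$ for each initial law. If, for some $K\in\R$,
\begin{equation}\label{osl}
\langle X-Y,\mathbf b(t,X)-\mathbf b(t,Y)\rangle\leq K\|X-Y\|_2^2
\end{equation}
for all $t$ and all tuples $X,Y$ in a common tracial algebra with laws in $\Sigma_R$, then any two solutions satisfy
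$$
W_2(\mu_t,\nu_t)\leq e^{Kt}\,W_2(\mu_0,\nu_0).
$$
\end{thm}

\begin{thm}[Existence principle for flows]\label{thm3}
Let $\delta:\A\to L^2(M)$ satisfy \eqref{A0}. There exist a tracial algebra $N\supset M$ and a flow $(\alpha_t)_{t\in\R}$ on $N$ such that $N$ is generated by the algebras $\alpha_t(M)$ and
\begin{equation}\label{flow}
\alpha_t(a)=a+\int_0^t\alpha_s(\delta a)\,ds\quad\text{in }L^2(N),\qquad\forall a\in\A,\ \forall t\in\R .
\end{equation}
\end{thm}

Theorem \ref{thm3} is proved first, in Section \ref{sec2}. Theorem \ref{thm1} is deduced from it in Section \ref{sec3}. Section \ref{sec4} contains the proofs of Theorem \ref{thm2} and of the propositions below.

\subsection{Examples}

\emph{Discontinuous drifts}: Let $q=q^*\in\Q$, let $\ell_1,\dots,\ell_m\in\R^d$, and let $g_1,\dots,g_m:\R\to\R$ be non-decreasing. Consider the rule
\begin{equation}\label{disc}
\mathbf b(t,X)=q_t(X)-\sum_{i=1}^m\ell_i\,g_i(\ell_i\cdot X).
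\end{equation}
It includes the Langevin dynamics of a polynomial potential to which terms such as $\tau|X_1-X_2|$ are added.

\begin{prop}\label{ex1}
For every $R$, the rule \eqref{disc} satisfies \eqref{osl} with some $K=K(q,R)$. Hence bounded solutions of \eqref{FP} with this rule are unique, and stable for $W_2$.
\end{prop}

\noindent
\emph{Eulerian and Lagrangian actions}: The first infimum below is an action on curves of laws, of the type used in \cite{CDG}. The second is the quadratic cost of a control, of the type used in \cite{BCG,GJNP}.

\begin{prop}\label{ex2}
For every continuous curve $\mu:[0,T]\to\Sigma_R$,
$$
\inf\big\{\|b\|_\mu^2:\ (\mu,b)\text{ solves \eqref{FP}}\big\}=\inf\int_0^T\|v_t\|_2^2\,dt .
$$
The second infimum is over all filtered tracial algebras, free Brownian motions $S$ and adapted self-adjoint processes $X,v$ such that $X_t=X_0+\int_0^tv_r\,dr+\sqrt\kappa S_t$ and $\lambda_{X_t}=\mu_t$. Both infima are attained when they are finite.
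\end{prop}

\noindent
\emph{Change of noise and time reversal}: Suppose that $\mu$ has conjugate variables \cite{Voi5} that are square-integrable in time. This means that some $\xi=\xi^*\in\H(\mu)$ satisfies $\langle\xi_{t,j},P\rangle=(\mu_t\otimes\mu_t)(\partial_jP)$ for a.e.~$t$, all $j$ and all $P$.

\begin{prop}\label{ex3}
If, in addition, $(\mu,b)$ solves \eqref{FP}, then for every $\kappa'\geq0$ the curve $\mu$ is the curve of marginals of a weak solution with noise $\kappa'$ and drift $b+\frac{\kappa-\kappa'}2\xi$. The same holds for $t\mapsto\mu_{T-t}$ with the drift $-(b+\frac{\kappa+\kappa'}2\xi)_{T-t}$.
\end{prop}

For $\kappa'=0$, the marginals of the diffusion are thus carried by an ordinary differential equation. For regular drifts, Dabrowski \cite{Dab2} proved the stronger statement that the reversed process itself solves a free stochastic equation.

\bigskip\noindent
\emph{Exponentiation}: Let $X$ be a self-adjoint tuple generating $M$. Following \cite{VoiC}, a field $K=K^*\in L^2(M)^d$ is called trace-preserving if $\langle K,DP(X)\rangle=0$ for all $P\in\P$. For a tuple $Y$ with the law of $X$, let $K(Y)$ be the corresponding element of $L^2(W^*(Y))^d$.

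\begin{prop}\label{ex4}
For every trace-preserving field $K$, there is a flow $\alpha$ on a tracial algebra $N\supset M$ with $\frac d{dt}\alpha_t(X)=\alpha_t(K)$ in $L^2$. If moreover
\begin{equation}\label{two}
|\langle Y-Y',K(Y)-K(Y')\rangle|\leq C\|Y-Y'\|_2^2
\end{equation}
for all pairs $Y,Y'$ in a common tracial algebra with $\lambda_Y=\lambda_{Y'}=\lambda_X$, then one can take $N=M$.
\end{prop}

Voiculescu showed that vectors tangent to the set of tuples with a given law are trace-preserving \cite[Remark 4.5]{VoiC}. The first assertion is the converse, after an extension of the algebra.

\bigskip\noindent
\emph{Counter-example}: One cannot take $N=M$ in Theorem \ref{thm3}, even if $M$ is commutative. Let $M$ consist of the pairs $(f_+,f_-)$ of functions in $L^\infty(\R/2\pi\mathbb Z)$ that agree on $[\pi,2\pi]$, with the normalized Lebesgue trace. Let $\A$ consist of the pairs of class $C^1$, and let $\delta=d/d\theta$. Then \eqref{A0} holds. Put $z=(e^{i\theta},e^{i\theta})$ and $p=1_{[\pi,2\pi]}(\theta)$. A flow on $M$ satisfying \eqref{flow} would have $\alpha_t(z)=e^{it}z$, so $\alpha_\pi$ would preserve $W^*(z)$ and exchange $p$ with $1-p$. This is impossible, because $pM=pW^*(z)$ while $(1-p)M\neq(1-p)W^*(z)$.

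\section{Structure of trace-preserving derivations}\label{sec2}

In this section $\delta$ satisfies \eqref{A0}. The identity $\tau(\delta(a^*a'))=0$ gives $\langle\delta a,a'\rangle=-\langle a,\delta a'\rangle$. Hence $\delta$ is closable in $L^2(M)$. Its closure is still denoted by $\delta$, and its domain by $V$. The closure is skew-symmetric and commutes with the involution.

\subsection{Markov maps}

The first step uses standard arguments from the theory of Dirichlet forms \cite{DL,Ouh}, which we give in full.

\begin{lem}\label{lattice}
If $y=y^*\in V$, then $y_\pm\in V$, $\langle\delta y_-,\delta y_+\rangle\leq0$ and $\langle y_-,\delta y_+\rangle=0$.
\end{lem}
\begin{proof}
Let $a=a^*\in\A$, and let $L_a,R_a$ be the commuting self-adjoint operators of left and right multiplication on $L^2(M)$. For a real polynomial $f$, the Leibniz rule gives $\delta f(a)=f^{[1]}(L_a,R_a)\delta a$, where $f^{[1]}(s,t)=(f(s)-f(t))/(s-t)$. Therefore, for every continuous $g$,
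\begin{equation}\label{chain}
\|\delta f(a)\|_2\leq\sup_{|s|\leq\|a\|}|f'(s)|\,\|\delta a\|_2,\qquad \tau\big(g(a)\,\delta f(a)\big)=\tau\big(g(a)f'(a)\,\delta a\big).
\end{equation}
Since $\delta$ is closed, approximation by polynomials shows that $f(a)\in V$ and that \eqref{chain} holds for all real $f\in C^1(\R)$.

Choose $f_k\in C^1(\R)$ vanishing on $(-\infty,0]$, with $0\leq f_k'\leq1$ and $|f_k(s)-s_+|\leq1/k$. Choose self-adjoint $a_k\in\A$ converging to $y$ in the graph norm. The map $x\mapsto x_+$ is the metric projection onto the positive cone of $L^2(M)$, hence a contraction. So $f_k(a_k)\to y_+$ and $(a_k)_-\to y_-$ in $L^2$. The sequence $\delta f_k(a_k)$ is bounded by \eqref{chain}. It follows that $y_\pm\in V$ and that $\delta f_k(a_k)\rightharpoonup\delta y_+$ weakly.

Applying \eqref{chain} to the $1$-Lipschitz function $2f_k(s)-s$ and passing to the limit, we get $\|\delta y_++\delta y_-\|_2\leq\|\delta y_+-\delta y_-\|_2$. This is the claimed inequality. Finally $s_-f_k'(s)=0$, so $\langle(a_k)_-,\delta f_k(a_k)\rangle=0$ by \eqref{chain}, and the limit gives the claimed identity.
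\end{proof}

\begin{prop}\label{markov}
There is a family $(\Phi_t)_{t\geq0}$ of Markov maps on $M$, strongly continuous on $L^2(M)$, such that $\Phi_0=\mathrm{id}$ and
\begin{equation}\label{dynkin}
\Phi_ta=a+\int_0^t\Phi_s\delta a\,ds,\qquad\forall a\in\A .
\end{equation}
\end{prop}
\begin{proof}
For $\varepsilon>0$, consider on $V$ the form
$$
\mathfrak a(x,y)=\varepsilon\langle\delta x,\delta y\rangle-\langle x,\delta y\rangle .
$$
We have $\Re\mathfrak a(x,x)=\varepsilon\|\delta x\|_2^2$. So $\mathfrak a+\lambda\langle\cdot,\cdot\rangle$ is bounded and coercive for the graph norm, for every $\lambda>0$. By the Lax--Milgram and Hille--Yosida theorems, the operator $A$ defined by $\mathfrak a(x,y)=-\langle x,Ay\rangle$ generates a contraction semigroup $\Psi^\varepsilon_t$ on $L^2(M)$. The vector $y=(\lambda-A)^{-1}g$ is the unique element of $V$ such that
\begin{equation}\label{res}
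\lambda\langle x,y\rangle+\mathfrak a(x,y)=\langle x,g\rangle,\qquad\forall x\in V .
\end{equation}

Let $g\geq0$. Then $y=y^*$ by uniqueness. The number $\langle y_-,\delta y_-\rangle$ is real, and it is purely imaginary by skew-symmetry, so it vanishes. Lemma \ref{lattice} now gives $\mathfrak a(y_-,y)\leq0$. Taking $x=y_-$ in \eqref{res}, we obtain $-\lambda\|y_-\|_2^2\geq\langle y_-,g\rangle\geq0$, that is, $y\geq0$.

The entrywise derivation on $M_n(\A)$ also satisfies \eqref{A0}, and its resolvent acts entrywise. Hence the resolvents are completely positive, and so is $\Psi_t^\varepsilon=\lim_n(1-tA/n)^{-n}$. Since $\mathfrak a(\cdot,1)=\mathfrak a(1,\cdot)=0$, the map $\Psi^\varepsilon_t$ fixes $1$ and preserves $\tau$. It therefore restricts to a Markov map on $M$.

For $a\in\A$, put $w=(1-A)^{-1}(a-\delta a)-a$. By \eqref{res},
$$
\langle x,w\rangle+\mathfrak a(x,w)=-\varepsilon\langle\delta x,\delta a\rangle,\qquad\forall x\in V.
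$$
The choice $x=w$ gives $\|w\|_2^2+\varepsilon\|\delta w\|_2^2\leq\varepsilon\|\delta w\|_2\|\delta a\|_2$, and hence $\|w\|_2\leq\frac12\sqrt\varepsilon\|\delta a\|_2$. Moreover $a+w$ is in the domain of $A$, with $A(a+w)=\delta a+w$. Consequently,
\begin{equation}\label{appdynkin}
\Big\|\Psi_t^\varepsilon a-a-\int_0^t\Psi_s^\varepsilon\delta a\,ds\Big\|_2\leq(2+t)\|w\|_2\leq(1+t)\sqrt\varepsilon\,\|\delta a\|_2 .
\end{equation}

Let $\Phi_t=\lim_{n\to\omega}\Psi_t^{1/n}$ in the weak operator topology of $L^2(M)$. The set of Markov maps is closed for this topology. By \eqref{appdynkin}, $\|\Phi_ta-\Phi_sa\|_2\leq|t-s|\,\|\delta a\|_2$ for $a\in\A$, and strong continuity follows by density. In the same way, for $x,y\in L^2(M)$ the functions $s\mapsto\langle y,\Psi_s^{1/n}x\rangle$ are asymptotically equicontinuous on bounded intervals. They therefore converge along $\omega$ uniformly on such intervals, and \eqref{appdynkin} yields \eqref{dynkin}.
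\end{proof}

We do not claim that $(\Phi_t)$ is a semigroup, and this will not be needed. For a Markov map $\Phi$ and $a,y\in L^2(M)$, define the cost $\mathfrak d_\Phi(a,y)\geq0$ by
\begin{equation}\label{cost}
\mathfrak d_\Phi(a,y)^2=\|a\|_2^2+\|y\|_2^2-2\Re\langle y,\Phi a\rangle=\|\Phi a-y\|_2^2+\big(\|a\|_2^2-\|\Phi a\|_2^2\big).
\end{equation}

\begin{lem}\label{small}
For every $a\in\A$, one has $\mathfrak d_{\Phi_h}(a,a+h\,\delta a)=o(h)$ as $h\downarrow0$.
\end{lem}
\begin{proof}
By \eqref{dynkin} and strong continuity, $\|\Phi_ha-a-h\,\delta a\|_2=o(h)$. For the other term of \eqref{cost}, consider the non-negative forms $E_t(x,y)=\langle x,y\rangle-\langle\Phi_tx,\Phi_ty\rangle$ and the function $e(t)=E_t(a,a)$. Since $\Re\langle a,\delta a\rangle=0$, the Cauchy--Schwarz inequality gives
$$
e'(t)=-2\Re\langle\Phi_ta,\Phi_t\delta a\rangle=2\Re E_t(a,\delta a)\leq2\,e(t)^{1/2}E_t(\delta a,\delta a)^{1/2}.
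$$
As $e(0)=0$, it follows that $e(h)^{1/2}\leq\int_0^hE_t(\delta a,\delta a)^{1/2}dt$. The integrand tends to $0$ with $t$, so $e(h)^{1/2}=o(h)$.
\end{proof}

\subsection{From Markov maps to unitaries}

The next proposition is the heart of the proof. Its first input is Shlyakhtenko's operator-valued semicircular system \cite{Shl}, recalled in Appendix \ref{appA}.

\begin{prop}\label{round}
There is a universal constant $C$ with the following property. For every Markov map $\Phi$ on $M$, there are a tracial algebra $N\supset M$ and a unitary $u\in N$ such that
$$
\|u^*au-y\|_1\leq C\,\mathfrak d_\Phi(a,y),\qquad\forall a\in M,\ \forall y\in L^2(M).
$$
\end{prop}
\begin{proof}
By density we may assume that $y\in M$. Let $c=\ell(\xi)+\ell(\zeta)^*\in N$ be the element given by Theorem \ref{circ}, and let $c=u|c|$ be its polar decomposition.

\medskip\noindent
\emph{Step 1: the law of $|c|$.} Consider the alternating tensors $\eta_0=\Omega$, $\eta_1=\xi$, $\eta_2=\zeta\otimes\xi$, $\eta_3=\xi\otimes\zeta\otimes\xi$, and so on, and put $\eta_{-1}=0$. Since $\Phi$ and $\Phi^\dagger$ are unital,
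$$
c\,\eta_n=\eta_{n+1}+\eta_{n-1}\quad(n\text{ even}),\qquad c^*\eta_n=\eta_{n+1}+\eta_{n-1}\quad(n\text{ odd}).
$$
Let $U_n$ be the Chebyshev polynomials, $U_n(2\cos\theta)=\sin((n+1)\theta)/\sin\theta$, which satisfy $xU_n=U_{n+1}+U_{n-1}$. The elements $U_{2k}(|c|)$ and $w_k=u\,U_{2k+1}(|c|)$ are polynomials in $c$ and $c^*$. By induction,
$$
U_{2k}(|c|)\,\Omega=\eta_{2k},\qquad w_k\Omega=\eta_{2k+1}.
$$
In particular $\tau(U_{2k}(|c|))=0$ for $k\geq1$. This determines the law of $|c|$: it has density $\frac1\pi\sqrt{4-x^2}$ on $[0,2]$. Thus $c$ has no kernel, and $u$ is unitary because $N$ is finite. The formula for $w_k\Omega$ also gives
\begin{equation}\label{wick}
E_M(w_k^*aw_l)=\delta_{kl}\,\Phi(\Phi^\dagger\Phi)^k(a),\qquad a\in M .
\end{equation}

\noindent
\emph{Step 2: an $L^2$ estimate.} Let $f$ be a real Lipschitz function on $[0,2]$ with $f(0)=0$. Put $F(\theta)=f(2\cos\theta)\sin\theta$ for $\theta\in[0,\pi/2]$, and expand $F(\theta)=\sum_{k\geq0}f_k\sin((2k+2)\theta)$. In the variable $\theta$, the law of $|c|$ is $\frac4\pi\sin^2\theta\,d\theta$. Hence $z=uf(|c|)$ equals $\sum_kf_kw_k$ in $L^2(N)$, and \eqref{wick} yields
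$$
\|az-zy\|_2^2=\sum_{k\geq0}f_k^2\Big(\|a\|_2^2+\|y\|_2^2-2\Re\langle y,\Phi(\Phi^\dagger\Phi)^ka\rangle\Big).
$$
The operator $\Theta(y,a)=(\Phi a,\Phi^\dagger y)$ is a self-adjoint contraction of $L^2(M)\oplus L^2(M)$. The expression in parentheses is the value of the quadratic form of $1-\Theta^{2k+1}$ at $(y,a)$. Since $1-s^n\leq n(1-s)$ on $[-1,1]$, it is at most $(2k+1)\,\mathfrak d_\Phi(a,y)^2$.

The function $F$ vanishes at both endpoints. So Parseval's identity for $F$ and $F'$, followed by the Cauchy--Schwarz inequality, gives
\begin{equation}\label{half}
\|az-zy\|_2^2\leq\mathfrak d_\Phi(a,y)^2\sum_k(2k+1)f_k^2\leq\frac4\pi\,\|F\|_{L^2}\|F'\|_{L^2}\;\mathfrak d_\Phi(a,y)^2 .
\end{equation}

\noindent
\emph{Step 3: summation in $L^1$.} For $j\geq0$, let $g_j$ be the restriction to $[0,2]$ of the piecewise linear hat function with support $[2^{-j},2^{2-j}]$ and value $1$ at $2^{1-j}$. Then $\sum_jg_j=1$ on $(0,2]$. Hence the elements $z_j=ug_j(|c|)$ satisfy $\sum_jz_j=u$ in $L^2(N)$.

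The function $F_j$ associated with $g_j$ is supported in an interval of length at most $C2^{-j}$, and $|F_j|\leq1$, $|F_j'|\leq C2^j$. Therefore $\|F_j\|_{L^2}\|F_j'\|_{L^2}\leq C$, and \eqref{half} gives
$$
\|az_j-z_jy\|_2\leq C\,\mathfrak d_\Phi(a,y)\qquad\text{for all }j .
$$
On the other hand, the support projections of $z_j$ have trace at most $C2^{-j}$ by Step 1. The left and right supports of an element have the same trace, so the same bound holds for $az_j$ and $z_jy$. It also holds for their difference, with $C$ doubled. By H\"older's inequality,
$$
\|az_j-z_jy\|_1\leq C2^{-j/2}\,\mathfrak d_\Phi(a,y).
$$
Summing over $j$ bounds $\|au-uy\|_1$, which equals $\|u^*au-y\|_1$.
\end{proof}

\subsection{Construction of the flow}

\noindent{\bf Proof of Thm.~\ref{thm3}}:
Apply Proposition \ref{round} to $\Phi_{1/n}$. We obtain tracial algebras $N_n\supset M$ and inner automorphisms $\beta_n$ of $N_n$. By Lemma \ref{small},
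\begin{equation}\label{step}
\varepsilon_n(a):=n\,\big\|\beta_n(a)-a-\tfrac1n\delta a\big\|_1\longrightarrow0,\qquad\forall a\in\A .
\end{equation}
Embed $M$ diagonally in $\prod_\omega N_n$. On this ultraproduct consider the commuting trace-preserving automorphisms
$$
\beta=(\beta_n)_\omega,\qquad\alpha_t=\big(\beta_n^{\lfloor nt\rfloor}\big)_\omega,\quad t\in\R .
$$
Let $N$ be the von Neumann algebra generated by all the $\alpha_t(M)$. By \eqref{step}, $\beta$ fixes $\A$ pointwise. It therefore fixes $M$, each $\alpha_t(M)$, and $N$. The product $\alpha_s\alpha_t$ is equal to $\alpha_{s+t}$ or to $\alpha_{s+t}\beta^{-1}$. Hence $(\alpha_t)$ restricts to a one-parameter group of automorphisms of $N$.

Let $a,a'\in\A$ and $k\geq0$. Telescoping gives $\|\beta_n^ja'-a'\|_1\leq\frac jn(\|\delta a'\|_1+\varepsilon_n(a'))$. Telescoping again,
$$
\big\|\beta_n^ka-a-\tfrac kna'\big\|_1\leq\frac kn\big(\varepsilon_n(a)+\|\delta a-a'\|_1\big)+\frac{k^2}{n^2}\big(\|\delta a'\|_1+\varepsilon_n(a')\big).
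$$
With $k=\lfloor nt\rfloor$ and $n\to\omega$, this becomes
$$
\|\alpha_t(a)-a-ta'\|_1\leq t\,\|\delta a-a'\|_1+t^2\|\delta a'\|_1,\qquad t\geq0 .
$$
Since $\A$ is dense in $L^1(M)$, we conclude that $t^{-1}(\alpha_t(a)-a)\to\delta a$ in $L^1(N)$ as $t\downarrow0$.

In particular $t\mapsto\alpha_t(a)$ is continuous in $L^1$, and also in $L^2$ because it is bounded in operator norm. Continuity extends to the $*$-algebra generated by the $\alpha_s(\A)$, and then by density to $L^1(N)$ and $L^2(N)$. So $\alpha$ is a flow, and $a$ belongs to the domain of its generator on $L^1(N)$, with image $\delta a$. This gives \eqref{flow} in $L^1(N)$. The integrand is continuous in $L^2(N)$, so the identity holds there as well. \hfill$\square$

\section{The duality between laws and processes}\label{sec3}

\subsection{Regularity issues}

Let $X,Y$ be self-adjoint tuples bounded by $R$, and let $P\in\P$. Expanding monomials gives
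\begin{equation}\label{taylor}
\begin{gathered}
\|P(Y)-P(X)\|_2\leq C\|Y-X\|_2,\\
\big|\tau(P(Y))-\tau(P(X))-\langle Y-X,DP(X)\rangle\big|\leq C\|Y-X\|_2^2,
\end{gathered}
\end{equation}
where $C$ depends on $P$ and $R$. The following lemma allows us to pass to the limit in equations with a rough drift.

\begin{lem}\label{closure}
Let $(\mu,b)$ satisfy \eqref{A1}. Let $X_t^n$ and $G_t^n$, $t\in I$, be self-adjoint tuples in tracial algebras $N_n$, uniformly bounded in operator norm, with $t\mapsto X^n_t$ piecewise $L^2$-continuous. Assume that, for some $C>0$ and some $\varepsilon_n\to0$:
\begin{itemize}
\item[(i)] $\lambda_{X_t^n}\to\mu_t$ for every $t$;
\item[(ii)] $\|X_t^n-X_s^n\|_2\leq C|t-s|^{1/2}+\varepsilon_n$ for all $s,t$;
\item[(iii)] for every $q\in\Q$ and all $s<t$,
$$
\limsup_n\Big\|X_t^n-X_s^n-(G_t^n-G_s^n)-\int_s^tq_r(X_r^n)\,dr\Big\|_2\leq C\|b-q\|_\mu .
$$
\end{itemize}
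Then, in $\prod_\omega N_n$, the path $X_t=(X_t^n)_\omega$ is $L^2$-continuous and has laws $\mu_t$. With $G_t=(G_t^n)_\omega$, it satisfies
$$
X_t-X_s=G_t-G_s+\int_s^tb_r(X_r)\,dr .
$$
\end{lem}
\begin{proof}
The laws and the continuity follow from (i) and (ii). By (ii) and \eqref{taylor}, the integral in (iii) differs in $L^2$ from a Riemann sum of mesh $h$ by at most $C_q(\sqrt h+\varepsilon_n)$. Hence these integrals represent $\int_s^tq_r(X_r)\,dr$ in the ultraproduct, and the bound in (iii) holds for $X$ and $G$. Let $q\to b$ in $\H(\mu)$. Then $q(X)\to b(X)$ in $L^2(I;L^2)$, and the identity follows.
\end{proof}

\subsection{The continuity equation}

\begin{prop}\label{cont}
Let $(\mu,b)$ satisfy \eqref{A1} and solve \eqref{FP} with $\kappa=0$ on a compact interval $I$. There is an $L^2$-continuous path $(Y_t)_{t\in I}$ in a tracial algebra such that $\lambda_{Y_t}=\mu_t$ and $Y_t-Y_s=\int_s^tb_r(Y_r)\,dr$.
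\end{prop}
\begin{proof}
We regard time as one more variable, which makes the problem stationary. After an affine change of time, $I=[0,1]$. Extend the solution to $\T=\R/2\mathbb Z$ by $\mu_{-t}=\mu_t$ and $b_{-t}=-b_t$. The equation then holds on $\T$.

On $C^1(\T)\otimes\P$ consider the trace $\tau(\varphi)=\frac12\int_\T\mu_t(\varphi_t)\,dt$. Let $M$ be the tracial algebra of its GNS representation, and let $\A$ be the image of $C^1(\T)\otimes\P$ in $M$. Then $x=(x_1,\dots,x_d)$ is a tuple in $M$, and $b\in L^2(M)^d$. Each $f\in L^\infty(\T)$ defines a central element of $M$, which we denote by $f(\mathbf t)$. With the notation $(A\otimes B)\#v=AvB$, put
$$
\delta\varphi=\partial_t\varphi+\sum_j(\partial_j\varphi)\#b_j\in L^2(M).
$$
This map satisfies the Leibniz rule and commutes with the involution. Moreover,
$$
\tau(\delta\varphi)=\frac12\int_\T\Big(\mu_t(\partial_t\varphi_t)+\langle b_t,D\varphi_t\rangle\Big)dt=\frac12\int_\T\frac d{dt}\,\mu_t(\varphi_t)\,dt=0 .
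$$
Hence $\langle\delta\varphi,\psi\rangle=-\langle\varphi,\delta\psi\rangle$, which shows that $\delta\varphi=0$ whenever $\varphi$ vanishes in $M$. So $\delta$ is well defined on $\A$ and satisfies \eqref{A0}. Let $N$ and $\alpha$ be given by Theorem \ref{thm3}.

The unitary $z=e^{i\pi\mathbf t}$ satisfies $\delta z=i\pi z$. By \eqref{flow}, $\alpha_s(z)=e^{i\pi s}z$, and therefore $\alpha_s(f(\mathbf t))=f(\mathbf t+s)$ for every $f\in L^\infty(\T)$. Since $\alpha_s(z)$ commutes with $\alpha_s(M)$, so does $z$. Thus $z$ is central in $N$.

For $0<\varepsilon<1$, let $p=1_{[0,\varepsilon]}(\mathbf t)$. We equip $pN$ with the trace $\tau_\varepsilon=\frac2\varepsilon\tau$ and the corresponding norm $\|\cdot\|_{2,\varepsilon}$, and we set $Z_t^\varepsilon=p\,\alpha_t(x)$. As $\alpha_{-t}(p)=1_{[t,t+\varepsilon]}(\mathbf t)$, we have, for $P\in\P$ and $y\in L^2(M)^d$,
\begin{equation}\label{cut}
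\tau_\varepsilon\big(P(Z_t^\varepsilon)\big)=\frac1\varepsilon\int_t^{t+\varepsilon}\mu_r(P)\,dr,\qquad\|p\,\alpha_t(y)\|_{2,\varepsilon}^2=\frac1\varepsilon\int_t^{t+\varepsilon}\|y_r\|_2^2\,dr .
\end{equation}
Let $q\in\Q$, extended in a $C^1$ way to $\T$. Since $\delta x=b$, formulas \eqref{flow} and \eqref{cut} and the Cauchy--Schwarz inequality give, for $0\leq s<t\leq1$,
\begin{equation}\label{cut2}
\Big\|Z_t^\varepsilon-Z_s^\varepsilon-\int_s^tp\,\alpha_r(q)\,dr\Big\|_{2,\varepsilon}\leq(t-s)^{1/2}\Big(\int_s^{t+\varepsilon}\|b_r-q_r\|_2^2\,dr\Big)^{1/2}.
\end{equation}
Furthermore $p\,\alpha_r(q)=p\,q_{\mathbf t+r}(\alpha_r(x))$, which differs from $q_r(Z_r^\varepsilon)$ by at most $C_q\varepsilon$ in operator norm.

We apply Lemma \ref{closure} with $\varepsilon=1/n$ and $G^n=0$. Condition (i) follows from \eqref{cut}, condition (ii) from \eqref{cut2} with $q=0$, and condition (iii) from \eqref{cut2} for general $q$.
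\end{proof}

\subsection{Removing the noise}

Let $\sigma$ be a standard free semicircular $d$-tuple, free from a tuple $X$ of law $\lambda$. We denote by $H_r\lambda$ the law of $X+\sqrt r\,\sigma$. The next lemma converts \eqref{FP} on a short interval into a continuity equation. It uses the known fact that adding a free variable replaces a drift by its conditional expectation; compare \cite[Prop.~5.14]{VoiC} and the final chapter of \cite{Gui}.

\begin{lem}\label{split}
Let $(\mu,b)$ solve \eqref{FP} on $[0,T]$, and let $J=[t_0,t_0+h]\subset[0,T]$. For $t\in J$ put $r(t)=\kappa(t_0+h-t)$ and $\nu_t=H_{r(t)}\mu_t$. There is $w=w^*\in\H(\nu)$ such that $(\nu,w)$ solves the continuity equation on $J$, and
\begin{equation}\label{west}
\|w\|_\nu\leq\|b\|_{\mu,J},\qquad\|w-q\|_\nu\leq\|b-q\|_{\mu,J}+C_qh\quad\forall q\in\Q .
\end{equation}
Here $C_q$ does not depend on $J$.
\end{lem}
\begin{proof}
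The curve $\nu$ is continuous with values in $\Sigma_{R+2\sqrt{\kappa T}}$. Fix $P\in\P$. By Appendix \ref{appB}, $F(r,\lambda)=(H_r\lambda)(P)$ is a polynomial in $r$ and in the moments $\lambda(m)$ of finitely many monomials $m$. Define
$$
Q_{r,\lambda}=\sum_m\frac{\partial F}{\partial\lambda(m)}(r,\lambda)\;m\ \in\P .
$$
Differentiating $F(r,H_\varepsilon\lambda)=F(r+\varepsilon,\lambda)$ at $\varepsilon=0$, we get
\begin{equation}\label{id1}
\L(\lambda,Q_{r,\lambda})=\partial_rF(r,\lambda).
\end{equation}
If $Y\in W^*(X)^d$ is self-adjoint, then $X+\varepsilon Y$ is free from $\sigma$. So $F(r,\lambda_{X+\varepsilon Y})=\tau(P(X+\varepsilon Y+\sqrt r\sigma))$, and differentiation gives
\begin{equation}\label{id2}
\langle Y,DQ_{r,\lambda}(X)\rangle=\langle Y,DP(X+\sqrt r\sigma)\rangle .
\end{equation}
By density, this remains true for $Y\in L^2(W^*(X))^d$.

The moments of $\mu_t$ are absolutely continuous in $t$, and hence so is $\nu_t(P)=F(r(t),\mu_t)$. Write $Q_t=Q_{r(t),\mu_t}$, and let $X$ have law $\mu_t$. The chain rule and \eqref{FP}, followed by \eqref{id1} and \eqref{id2}, give for a.e.~$t$
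\begin{equation}\label{dnu}
\frac d{dt}\nu_t(P)=-\kappa\,\partial_rF+\kappa\,\L(\mu_t,Q_t)+\langle b_t,DQ_t\rangle=\big\langle b_t(X),DP\big(X+\sqrt{r(t)}\,\sigma\big)\big\rangle .
\end{equation}

Let $\rho_t$ be the joint law of $(X,\sigma)$, and let $\mathscr K=\int_J^\oplus L^2(\rho_t)^d\,dt$. Evaluation at $X$ embeds $\H(\mu|_J)$ isometrically in $\mathscr K$. Evaluation at $X+\sqrt{r(t)}\sigma$ does the same for $\H(\nu)$. Let $w$ be the orthogonal projection of $b$ onto the image of $\H(\nu)$. This image is invariant under the involution and under multiplication by $L^\infty(J)$. Hence $w=w^*$, and the integral of \eqref{dnu} over any subinterval of $J$ equals that of $\langle w_t,DP\rangle$. This is the continuity equation.

The first bound in \eqref{west} is clear. Since the projection fixes $q(X+\sqrt r\sigma)$,
$$
\|w-q\|_\nu\leq\|b-q(X+\sqrt r\sigma)\|_{\mathscr K}\leq\|b-q\|_{\mu,J}+\|q(X)-q(X+\sqrt r\sigma)\|_{\mathscr K}.
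$$
By \eqref{taylor}, the last term is at most $C_q\sqrt h\cdot|J|^{1/2}=C_qh$.
\end{proof}

\subsection{Duality}

We begin with the easy direction. It is a form of the free It\^o formula \cite{BS1}, which we prove at the regularity needed here.

\begin{prop}\label{ito}
Let $X$ be an adapted path with laws $\mu_t\in\Sigma_R$. Assume that $X_t=X_0+\int_0^tv_r\,dr+\sqrt\kappa S_t$, where $v=v^*\in L^2([0,T];L^2(N)^d)$. Let $b\in\H(\mu)$ be such that $b(X)$ is the orthogonal projection of $v$ onto the image of $\H(\mu)$. Then $(\mu,b)$ solves \eqref{FP}.
\end{prop}
\begin{proof}
Let $t-s=h$ and $Y=X_s+\sqrt\kappa(S_t-S_s)$. The law of $Y$ is $H_{\kappa h}\mu_s$, so
$$
\tau(P(Y))-\mu_s(P)=\kappa h\,\L(\mu_s,P)+O(h^2).
$$
Moreover $X_t-Y=\int_s^tv_r\,dr$, and $\|Y-X_r\|_2\leq C\sqrt h$ for $r\in[s,t]$. By \eqref{taylor},
$$
\mu_t(P)-\tau(P(Y))=\int_s^t\langle v_r,DP(X_r)\rangle\,dr+O\Big(\sqrt h\int_s^t\|v_r\|_2\,dr+h\int_s^t\|v_r\|_2^2\,dr\Big).
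$$
Add these two identities, sum over a partition of a given interval, and let the mesh tend to zero. The error terms disappear. Finally $v$ may be replaced by $b(X)$, because $DP$ multiplied by the indicator of the interval belongs to $\H(\mu)$.
\end{proof}

\noindent{\bf Proof of Thm.~\ref{thm1}}:
The marginals of a weak solution solve \eqref{FP} by Proposition \ref{ito}. It remains to prove the last assertion of the theorem, which contains the converse.

Fix $n$, and put $h=T/n$, $t_k=kh$ and $J_k=[t_k,t_{k+1}]$. We construct tracial algebras $B=B_0\subset B_1\subset\dots\subset B_n$, together with tuples $X^i_{(k)}\in B_k^d$ of laws $\mu^i_{t_k}$ and tuples $S_{(k)}\in B_k^d$. We start from $X^i_{(0)}=X^i_0$ and $S_{(0)}=0$.

Given $B_k$, form its free product with the algebra of a standard semicircular $d$-tuple $\sigma_k$, and set $S_{(k+1)}=S_{(k)}+\sqrt h\,\sigma_k$. Let $(\nu^i,w^i)$ be the solution of the continuity equation on $J_k$ given by Lemma \ref{split}, and let $(Y^i_t)_{t\in J_k}$ be the path given by Proposition \ref{cont}. The tuples
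$$
X^i_{(k)}+\sqrt{\kappa h}\,\sigma_k\qquad\text{and}\qquad Y^i_{t_k}
$$
have the same law $H_{\kappa h}\mu^i_{t_k}$, so they generate isomorphic tracial algebras. We identify them by an amalgamated free product, successively for $i=1,\dots,m$, and call the resulting algebra $B_{k+1}$. We set $X^i_{(k+1)}=Y^i_{t_{k+1}}$. Its law is $\nu^i_{t_{k+1}}=\mu^i_{t_{k+1}}$, as required.

We now drop the index $i$. By construction,
\begin{equation}\label{scheme}
X_{(k+1)}-X_{(k)}-\sqrt\kappa\,\big(S_{(k+1)}-S_{(k)}\big)=\int_{J_k}w_r(Y_r)\,dr .
\end{equation}
Put $\Lambda=\|b\|_\mu+\sqrt{\kappa d}$. The first bound in \eqref{west} and the Cauchy--Schwarz inequality give
\begin{equation}\label{holder}
\|X_{(l)}-X_{(k)}\|_2\leq\Lambda\,|t_l-t_k|^{1/2},\qquad\|Y_r-X_{(k)}\|_2\leq\Lambda\sqrt h\quad(r\in J_k).
\end{equation}
The second bound in \eqref{west}, together with \eqref{taylor} and \eqref{holder}, gives for $q\in\Q$
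\begin{equation}\label{consist}
\sum_k\Big\|\int_{J_k}\big(w_r(Y_r)-q_r(X_{(k)})\big)\,dr\Big\|_2\leq\sum_k\sqrt h\,\big(\|b-q\|_{\mu,J_k}+C'_qh\big)\leq\sqrt T\,\|b-q\|_\mu+C'_qT\sqrt h .
\end{equation}

Define $X^n_t=X_{(\lfloor t/h\rfloor)}$, $S^n_t=S_{(\lfloor t/h\rfloor)}$ and $G^n_t=\sqrt\kappa\,S^n_t$. The components of $X^n_t$ are bounded by $R$, and those of $S^n_t$ by $2\sqrt T$. Conditions (i)--(iii) of Lemma \ref{closure} follow from the continuity of $\mu$ and from \eqref{scheme}--\eqref{consist}; the incomplete intervals at the two ends contribute $O(h)$. Hence, in the ultraproduct of the algebras $B_n$, the paths $X_t=(X_t^n)_\omega$ have laws $\mu_t$ and satisfy \eqref{SDE} with $S_t=(S_t^n)_\omega$. The process $S$ is the same for all $i$.

Let $N_t$ be the ultraproduct of the subalgebras $B_{\lfloor t/h\rfloor}$. This is a filtration with $B\subset N_0$, and $X$ and $S$ are adapted to it. Each $\sigma_k$ is free from $B_k$. Therefore $S^n_t-S^n_s$ is a semicircular family of variance $t-s+O(h)$ that is free from $B_{\lfloor s/h\rfloor}$. These properties pass to the ultraproduct, so $S$ is a free Brownian motion. \hfill$\square$

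\section{Uniqueness principle and applications}\label{sec4}

Once two solutions are realized with the same noise, uniqueness follows as in the classical argument of Yamada and Watanabe \cite{YW}.

\medskip\noindent{\bf Proof of Thm.~\ref{thm2}}:
Let $\mu$ and $\nu$ be two solutions with rule $\mathbf b$. Let $X_0,Y_0$ be tuples of laws $\mu_0,\nu_0$ in a common tracial algebra. Theorem \ref{thm1}, with $m=2$, gives weak solutions $X$ and $Y$ with these initial values, with marginals $\mu$ and $\nu$, and with the same $S$.

If $\mu_0=\nu_0$, we choose $X_0=Y_0$. Pathwise uniqueness then gives $X=Y$, and hence $\mu=\nu$.

Under \eqref{osl}, note that the noise cancels in $X-Y$. This difference is thus absolutely continuous in $L^2$, and
$$
\frac d{dt}\|X_t-Y_t\|_2^2=2\langle X_t-Y_t,\mathbf b(t,X_t)-\mathbf b(t,Y_t)\rangle\leq2K\|X_t-Y_t\|_2^2\qquad\text{for a.e. }t .
$$
So $W_2(\mu_t,\nu_t)\leq e^{Kt}\|X_0-Y_0\|_2$, and we take the infimum over $(X_0,Y_0)$. \hfill$\square$

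\medskip\noindent{\bf Proof of Prop.~\ref{ex1}}:
The polynomial part of the rule is Lipschitz by \eqref{taylor}. For self-adjoint $A,A'$, let $\pi$ be the joint spectral measure of the commuting operators $L_A$ and $R_{A'}$ in the vector $1\in L^2$. It is a positive measure with $\int f(s)g(t)\,d\pi=\tau(f(A)g(A'))$. For non-decreasing $g$,
$$
\tau\big((A-A')(g(A)-g(A'))\big)=\int(s-t)\big(g(s)-g(t)\big)\,d\pi(s,t)\geq0 .
$$
Taking $A=\ell_i\cdot X$, $A'=\ell_i\cdot Y$ and $g=g_i$ shows that the other terms of \eqref{disc} contribute non-positively to \eqref{osl}. Theorem \ref{thm2} concludes the proof. \hfill$\square$

\medskip\noindent{\bf Proof of Prop.~\ref{ex2} and \ref{ex3}}:
Given $b$, Theorem \ref{thm1} produces a process with the control $v=b(X)$, whose cost is $\|b\|_\mu^2$. Given a process, Proposition \ref{ito} produces a drift $b$ with $\|b\|_\mu^2\leq\int_0^T\|v_t\|_2^2\,dt$. So the two infima agree. The admissible drifts form a closed convex subset of $\H(\mu)$. Hence the first infimum is attained when it is finite, and then so is the second.

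Under the hypothesis of Proposition \ref{ex3}, we have $\L(\mu_t,P)=\frac12\langle\xi_t,DP\rangle$ for a.e.~$t$. Substitution in \eqref{FP} shows that both pairs in the statement solve the Fokker--Planck equation with noise $\kappa'$. Theorem \ref{thm1} applies to each of them. \hfill$\square$

\medskip\noindent{\bf Proof of Prop.~\ref{ex4}}:
Put $\delta(P(X))=\sum_j(\partial_jP)(X)\#K_j$. Its trace is $\langle K,DP(X)\rangle=0$. As in the proof of Proposition \ref{cont}, $\delta$ is therefore well defined on the algebra generated by $X$, and it satisfies \eqref{A0}. Theorem \ref{thm3} gives $N$ and $\alpha$, and the path $Y_t=\alpha_t(X)$ solves $\dot Y_t=\alpha_t(K)=K(Y_t)$.

Assume \eqref{two}. In $N*_MN$, the two copies of $Y$ solve the same equation and have the same initial value $X$. By Gronwall's lemma they coincide for all $t\in\R$. The two copies of $N$ intersect in $M$, so $\alpha_t(X)\in M^d$ for all $t$. Since the algebras $\alpha_t(M)$ generate $N$, we get $N=M$. \hfill$\square$

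\appendix
\begin{center}{\bf Appendix}\end{center}
We state here the known results that were used above.

\section{Operator-valued circular elements}\label{appA}

Let $\Phi$ be a Markov map on $(M,\tau)$. Let $\mathcal K$ be the Hilbert $M$-bimodule generated by two vectors $\xi,\zeta$ with $M$-valued inner products
$$
\langle\xi,a\xi\rangle_M=\Phi(a),\qquad\langle\zeta,a\zeta\rangle_M=\Phi^\dagger(a),\qquad\langle\xi,a\zeta\rangle_M=0 .
$$
The Fock module $\bigoplus_{n\geq0}\mathcal K^{\otimes_Mn}$ has vacuum $\Omega=1\in M$. Its inner product is determined by $\langle\eta\otimes\theta,\eta'\otimes\theta'\rangle_M=\langle\theta,\langle\eta,\eta'\rangle_M\theta'\rangle_M$. The creation operators are $\ell(\eta)\theta=\eta\otimes\theta$.

\begin{thm}[Shlyakhtenko {\cite[Section 2]{Shl}}]\label{circ}
The algebra $M$ and the operator $c=\ell(\xi)+\ell(\zeta)^*$ generate a von Neumann algebra $N\supset M$ on which $E_M(x)=\langle\Omega,x\Omega\rangle_M$ is a faithful normal conditional expectation, and $\tau\circ E_M$ is a trace.
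\end{thm}

The result in \cite{Shl} is stated for semicircular systems whose covariance $(\Gamma_{ij})$ is normal, completely positive and satisfies $\tau(\Gamma_{ij}(a)a')=\tau(a\,\Gamma_{ji}(a'))$. We apply it to $s_1=(c+c^*)/\sqrt2$ and $s_2=(c-c^*)/(i\sqrt2)$. Their covariance is
$$
\Gamma_{11}=\Gamma_{22}=\frac{\Phi+\Phi^\dagger}2,\qquad\Gamma_{12}=-\Gamma_{21}=\frac{\Phi-\Phi^\dagger}{2i},
$$
and the symmetry condition follows from $\tau(\Phi(a)a')=\tau(a\,\Phi^\dagger(a'))$.

\section{Free products, ultraproducts and the free heat flow}\label{appB}

We refer to \cite{VDN,AP} for the following facts.
\begin{itemize}
\item Given inclusions $B\subset M_1$ and $B\subset M_2$ of tracial algebras, the amalgamated free product $M_1*_BM_2$ is a tracial algebra containing $M_1$ and $M_2$. In it the two copies of $B$ are identified, and $M_1\cap M_2=B$.
\item The ultraproduct $\prod_\omega N_n$ of tracial algebras is the algebra of bounded sequences modulo those with $\lim_\omega\|x_n\|_2=0$. It is a tracial algebra with $\tau((x_n)_\omega)=\lim_\omega\tau(x_n)$. The $L^1$ norms, $L^2$ norms and moments of its elements are the corresponding limits. In particular, freeness passes to ultraproducts.
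\item If $\sigma$ is a standard semicircular family free from $X$, then a mixed moment of $X$ and $\sigma$ is a sum, over the non-crossing pairings of the letters $\sigma_j$, of products of moments of $X$. Consequently $(H_r\lambda)(P)$ is a polynomial in $r$ and in finitely many moments of $\lambda$. The terms with a single pair give $\partial_r(H_r\lambda)(P)|_{r=0}=\L(\lambda,P)$. Also $H_rH_s=H_{r+s}$.
\end{itemize}

\end{document}
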